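\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eo}{eo}
\DeclareMathOperator{\ex}{ex}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{The permanent of a random symmetric matrix,\\ up to a quasipolynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $M_n$ be a uniformly random symmetric $n\times n$ matrix with $\pm1$ entries. Kwan and Sauermann showed that typically $|\per M_n|=n^{n/2+o(n)}$. We prove that $|\per M_n|=\sqrt{n!}\,\exp(O(\log^6n))$ with probability $1-n^{-1/2+o(1)}$. The proof compares the permanent with a positive partition function, and uses an exact formula for the second moment of a symmetric Gaussian permanent weighted by a function of the spectrum.
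\end{abstract}

\section{Introduction}

The \emph{permanent} of an $n\times n$ matrix $M$ is
\[
\per M=\sum_{\pi\in S_n}\prod_{i=1}^nM_{i,\pi(i)}.
\]
For a random sign matrix, one expects the permanent to be about as large as the determinant, namely $\sqrt{n!}$ up to a polynomial factor. This is hard to confirm, because the permanent has no interpretation in terms of volumes or eigenvalues.

For a matrix $A_n$ with independent Rademacher entries, Tao and Vu~\cite{TV09} proved that typically $|\per A_n|=n^{n/2+o(n)}$. Chen~\cite{Che26} recently sharpened the lower bound to $e^{-Cn}\sqrt{n!}$, and Hunter, Kwan and Sauermann~\cite{HKS25} showed that the point probabilities of $\per A_n$ are exponentially small. For independent \emph{Gaussian} entries, Koehler and Leung~\cite{KL26} determined the magnitude up to a polynomial factor, and there are related results for Gaussian hafnians~\cite{Pan26,Zha26}. The argument in \cite{KL26} uses both Gaussianity and the linearity of the permanent in each independent column.

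This paper concerns the symmetric matrix $M_n$ whose entries on and above the diagonal are independent Rademacher variables. Here the permanent is quadratic in the entries of each row. The determinant of $M_n$ is well understood~\cite{BM19}. For the permanent, the best result we know of is the theorem of Kwan and Sauermann~\cite{KS22}, that $|\per M_n|=n^{n/2+o(n)}$ with probability $1-n^{-c}$. We reduce the error in $\log|\per M_n|$ from $o(n\log n)$ to a power of $\log n$.

\begin{thm}\label{thm:main}
With probability $1-n^{-1/2+o(1)}$, we have $|\per M_n|=\sqrt{n!}\,\exp(O(\log^6n))$.
\end{thm}

In particular, $|\per M_n|^{1/n}$ is typically $(1+o(1))\sqrt{n/e}$. To our knowledge this was not known for sign matrices even without symmetry. Theorem~\ref{thm:main} combines two statements, of which the upper bound is routine.

\begin{prop}\label{prop:upper}
We have $\E[(\per M_n)^2]\le\binom{n+2}2n!$. Hence $\Pr(|\per M_n|\ge n^2\sqrt{n!})\le n^{-2}$ for $n\ge4$.
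\end{prop}

Our main result is the lower bound, which holds around every centre.

\begin{thm}\label{thm:lower}
There is an absolute constant $C$ such that
\[
\sup_{x\in\mathbb R}\Pr\left(|\per M_n-x|\le e^{-C\log^6n}\sqrt{n!}\right)\le n^{-1/2+o(1)}.
\]
\end{thm}

This also improves the probability estimate of \cite{KS22}, where the exponent $c=1/150$ is given and $1/2$ is identified as a barrier. We do not obtain the expected optimal statement, with $\log n$ in place of $\log^6n$; see Section~\ref{sec:concluding}.

\textbf{Notation.} We call the elements of $[n]=\{1,\dots,n\}$ \emph{vertices}, and view each $M_k$ as the top left corner of $M_{k+1}$. The submatrix with rows $A$ and columns $B$ is $M[A,B]$, and $M[A]=M[A,A]$. We write $A+a$ for $A\cup\{a\}$. For a graph $H$, possibly with loops, $|H|$ is its number of edges and $M_H=\prod_{ij\in H}M_{ij}$. The letters $C,c$ denote positive absolute constants that may change from line to line. All matrices are assumed to be sufficiently large.

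\section{Proof of Proposition~\ref{prop:upper}: the cycle expansion}

A \emph{cycle packing} is a vertex-disjoint union $H$ of loops and cycles of length at least three. Let $w(H)=2^k$, where $k$ is the number of components other than loops. For a standard Gaussian $g$, let $\mu_j(z)=\E(z+g)^j$. This counts the involutions of $j$ points, with weight $z$ for each fixed point. Every 2-cycle of a permutation contributes $M_{ij}^2=1$ to the permanent, so
\begin{equation}\label{eq:cycle}
\per(M_n+zI)=\sum_{H\text{ cycle packing}}w(H)\,\mu_{n-|H|}(z)\,M_H.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
The monomials $M_H$ are orthonormal, and $\mu_j(0)^2\le j!$. The sum of $w(H)^2$ over packings covering a given $k$-set is at most $\sum_{\pi\in S_k}2^{\operatorname{cyc}(\pi)}=(k+1)!$, where $\operatorname{cyc}$ counts cycles. So $\E[(\per M_n)^2]\le\sum_k\binom nk(k+1)!(n-k)!=\binom{n+2}2n!$. Now apply Markov's inequality.
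\end{proof}

\section{Structure of the proof of Theorem~\ref{thm:lower}}\label{sec:structure}

We first work with a matrix of size $N$, slightly smaller than $n$. For a large absolute integer constant $C_1$, set
\[
L=\lceil100\log^2N\rceil,\qquad d=C_1L^2,\qquad m=\lceil500d\log N\rceil,\qquad n_0=N-5L.
\]
Call the vertices in $[N]\setminus[n_0]$ \emph{spare}. For a function $f$ of $M_N$, let $\|f\|_*=\E[f^2\mid M_{n_0}]^{1/2}$. Finally, define
\[
R(z)=e^{-z\sqrt N}\per(M_N+zI).
\]
The first key lemma says that the permanent is large after a small diagonal shift.

\begin{lem}\label{lem:shift}
With probability $1-O(1/N)$, we have $\|R(L)\|_*\ge2e^{-L^2/2}\sqrt{N!}$.
\end{lem}

Expanding $R(L)$ directly involves principal minors that omit about $L\sqrt N$ vertices. The second lemma says that, typically, omitting $O(\log^5N)$ vertices is enough.

\begin{lem}\label{lem:approx}
There are deterministic real numbers $b_S$, for $S\subseteq[N]$ with $|S|\le10m$, such that $\sum_S|b_S|\le N^{11m}$ and, with probability $1-O(1/N)$,
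\[
\Big\|R(L)-\sum_Sb_S\per M_N[[N]\setminus S]\Big\|_*\le e^{-L^2}\sqrt{N!}.
\]
\end{lem}

The third lemma passes from such a minor to the full permanent. For a vertex set $A$, extend $M[A]$ by $r$ new independent random vertices. Let $Z_r(A)$ be the expected squared permanent of the result, conditional on $M[A]$.

\begin{lem}\label{lem:endgame}
Fix $K\ge1$, and let $k=\lceil K\log^5n\rceil$ and $n_0=n-300k$. For $\lambda>0$, let $\mathcal E$ be the event that $Z_r(A)\ge\lambda^2$ for some $r\le\log^3n$ and some $A\subseteq[n_0]$ with $|A|\ge n_0-k$. Then, uniformly in $x$ and $\lambda$,
\[
\Pr\left(\mathcal E\text{ and }|\per M_n-x|\le2^{-\log^3n}\lambda\right)\le n^{-1/2+o(1)}.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $K$ large in terms of $C_1$, and choose $N\le n$ with $N-5L=n-300k$. This is possible because $N-5L$ increases by at most one when $N$ does. By Lemmas~\ref{lem:shift} and~\ref{lem:approx}, with probability $1-O(1/n)$ some $S$ with $|S|\le10m\le k$ satisfies
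\[
\|\per M_N[[N]\setminus S]\|_*\ge\lambda:=e^{-L^2/2}N^{-11m}\sqrt{N!}.
\]
The square of the left side is $Z_r([n_0]\setminus S)$ for some $r\le5L$, so $\mathcal E$ holds. Since $N!\ge n!\,n^{-300k}$, we have $\lambda\ge\sqrt{n!}\exp(-O(\log^6n))$. Lemma~\ref{lem:endgame} finishes the proof.
\end{proof}

The arguments of \cite{TV09,KS22,Che26} grow large minors through about $n$ exposure steps, with a loss at each step. We use that idea only for the last $O(\log^5n)$ vertices, in Lemma~\ref{lem:endgame}.

For Lemma~\ref{lem:shift}, we observe that \eqref{eq:cycle} resembles the high-temperature expansion of a spin glass (compare \cite{ALR87}). The spin glass partition function is positive, and the spare vertices let us account for the difference between the two expansions.

Lemma~\ref{lem:approx} comes from a Taylor expansion of $R$, in the spirit of Barvinok's method~\cite{Bar17}. A plain second moment estimate for the remainder is far too weak. We will see that it is dominated by matrices with an eigenvalue beyond the edge of the spectrum, and that these can be discarded.

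\textbf{Organization of the rest of the paper.} Section~\ref{sec:tools} lists the known results we use. The three lemmas are proved in Sections~\ref{sec:shift}, \ref{sec:approx} and~\ref{sec:endgame}.

\section{Probabilistic tools}\label{sec:tools}

We begin with two facts about independent Rademacher variables $\xi=(\xi_1,\dots,\xi_n)$.

\begin{thm}[Erd\H os~\cite{Erd45}]\label{thm:LO}
If $|c_j|>\lambda$ for at least $r\ge1$ indices $j\in[n]$, then $\Pr(|c_0+\sum_jc_j\xi_j|\le\lambda)\le r^{-1/2}$.
\end{thm}

\begin{thm}[Kane~\cite{Kan14}]\label{thm:kane}
Let $f$ be a quadratic polynomial. The expected number of coordinates whose flip changes $\one(f(\xi)>0)$ is at most $\sqrt n\log^Cn$.
\end{thm}

The next statement is hypercontractivity~\cite[Chapters 9 and 11]{OD14}, followed by the Paley--Zygmund inequality.

\begin{thm}\label{thm:hyper}
Let $f$ be a polynomial of degree at most $D$ in independent variables, each Rademacher or centred Gaussian. Then $\E f^4\le9^D(\E f^2)^2$, and hence $\Pr(f^2\ge\E f^2/4)\ge9^{-D}/2$.
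\end{thm}

\begin{thm}[Hanson--Wright, see \cite{RV13}]\label{thm:HW}
Let $x$ have independent coordinates, each Rademacher, standard Gaussian or zero. For any nonzero matrix $B$ and $u\ge1$, we have $\Pr(|x^TBx-\E x^TBx|\ge u\|B\|_{\rm HS})\le2e^{-cu}$.
\end{thm}

\begin{thm}[Carlen, Lieb and Loss~\cite{CLL06}]\label{thm:CLL}
Every real $n\times n$ matrix $B$ satisfies $|\per B|/n!\le\prod_i(\frac1n\sum_jB_{ij}^2)^{1/2}$.
\end{thm}

A \emph{GOE matrix} is a symmetric matrix with independent centred Gaussian entries, of variance $1$ above the diagonal and $2$ on it. Call a probability \emph{negligible} if it is at most $\exp(-\log^KN)$ for every fixed $K$ and large $N$. Throughout, let $E=2+N^{-0.6}$.

\begin{lem}\label{lem:rigid}
Let $M$ be a GOE or symmetric Rademacher matrix of size between $N-4$ and $N$. Except with negligible probability, $E-M/\sqrt N$ is positive definite and its inverse $G$ satisfies $N^{-1}\tr G=1+O(N^{-0.3})$ and $\tr G^2=O(N^{1.3})$.
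\end{lem}

\begin{proof}
Let $\lambda_j$ be the eigenvalues of $M/\sqrt N$ in decreasing order, and $\gamma_j$ the corresponding quantiles of the semicircle law. The rigidity theorem of Erd\H os, Yau and Yin~\cite[Theorem 2.2]{EYY12} says that, except with negligible probability, $|\lambda_j-\gamma_j|\le N^{-2/3+o(1)}\min(j,N+1-j)^{-1/3}$ for all $j$. In that case $E-\lambda_j$ and $E-\gamma_j$ both have order $N^{-0.6}+(j/N)^{2/3}$. Summing over $j$ gives the bound on $\tr G^2$. It also shows that $N^{-1}\tr G$ is within $N^{-0.4+o(1)}$ of the semicircle value $(E-\sqrt{E^2-4})/2=1+O(N^{-0.3})$.
\end{proof}

Finally, let $\Gamma_z$ be the Gaussian law with mean $z$ and variance one. The function $l\log x-x^2/2$ has second derivative at most $-1$, and its maximum, at $\sqrt l$, is at most $\frac12\log l!$. So for every integer $l\ge0$,
\begin{equation}\label{eq:gauss}
|x|^l\,\Gamma_z(dx)\le\sqrt{l!}\,e^{z\sqrt N}\exp\Big(-\tfrac12(|x|-\sqrt l)^2+z(x-\sqrt N)-\tfrac12z^2\Big)\,dx.
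\end{equation}

\section{Proof of Lemma~\ref{lem:shift}: comparison with a positive partition function}\label{sec:shift}

For $0<t<1/2$ and an $n\times n$ symmetric Rademacher matrix $M$, define
\[
Y_t=\E_\theta\prod_{u<v}\big(1+2tM_{uv}\cos(\theta_u-\theta_v)\big)\prod_v(1+tM_{vv})>0,
\]
where $\theta_1,\dots,\theta_n$ are independent uniform angles.

\subsection{The lower tail of the partition function}

\begin{lem}\label{lem:XY}
If $t^2n<1$, then $\E Y_t^2\le(1-t^2n)^{-2}$. If $t^2n\le1-C_2/\sqrt n$ for a sufficiently large constant $C_2$, then $\E Y_t^{-s}\le Cn$, where $s=1/(2\log n)$.
\end{lem}

The interpolation in Step 2 below is a reweighted version of an argument for the Sherrington--Kirkpatrick model, used by Chatterjee~\cite{Cha09} and, at the critical temperature, by Chen and Lam~\cite{CL19}.

\begin{proof}
Let $K_\theta$ be the vector with a coordinate $2t\cos(\theta_u-\theta_v)$ for each pair $u<v$ and a coordinate $\sqrt2t$ for each $v$. Then
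\[
q(\theta,\theta'):=K_\theta\cdot K_{\theta'}=t^2\Big|\sum_ve^{i(\theta_v-\theta'_v)}\Big|^2+t^2\Big|\sum_ve^{i(\theta_v+\theta'_v)}\Big|^2\ge0.
\]
Let $a,b$ be independent centred complex Gaussians whose real and imaginary parts are independent with variance $2\lambda t^2$. Define $\rho_v\ge0$ and $\alpha_v$ by $\rho_ve^{i\alpha_v}=ae^{i\theta_v}+\bar be^{-i\theta_v}$. Then
\begin{equation}\label{eq:HS}
e^{\lambda q(\theta,\theta')}=\E_{a,b}\exp\sum_v\rho_v\cos(\alpha_v-\theta'_v).
\end{equation}
Using $1+y\le e^y$, we get $\E Y_t^2\le\E_{\theta,\theta'}e^{q(\theta,\theta')}$. The angles $\theta_v\pm\theta'_v$ are independent and uniform, and $\E e^{\rho\cos\omega}\le e^{\rho^2/4}$ for a uniform angle $\omega$. So \eqref{eq:HS} with $\lambda=1$ gives $\E Y_t^2\le\E e^{n(|a|^2+|b|^2)/4}=(1-t^2n)^{-2}$. It remains to bound the negative moment.

\emph{Step 1: an overlap estimate.} Call $\theta$ \emph{spread} if the empirical distribution function of the $\theta_v$ modulo $\pi$ is everywhere within $n^{-1/2}$ of the uniform one. By the Dvoretzky--Kiefer--Wolfowitz inequality~\cite{Mas90}, this has probability at least $1-2e^{-2}>1/2$. For spread $\theta$, integration by parts shows that the average of $f(\theta_v)$, for a $\pi$-periodic $f$, differs from the mean of $f$ by at most $n^{-1/2}$ times the variation of $f$ over a period.

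A \emph{signed permutation} permutes the coordinates and adds $\pi$ to some of them. Let $\lambda_*=1+n^{-1/2}$. We claim that for spread $\theta,\theta'$ and a uniformly random signed permutation $\sigma$,
\begin{equation}\label{eq:overlap}
\E_\sigma e^{\lambda_*q(\theta,\sigma\theta')}\le n.
\end{equation}
For fixed $a,b$, the average over $\sigma$ of the integrand in \eqref{eq:HS} is $\per B/n!$, where $B_{vw}=\cosh(\rho_v\cos(\alpha_v-\theta'_w))$. The function $\cosh^2(\rho\cos\omega)$ has mean $1+\sum_{j\ge1}\rho^{2j}/(2j!^2)\le e^{\rho^2/2}$ and variation $2\sinh^2\rho\le C\rho^2e^{\rho^2/2}$. Theorem~\ref{thm:CLL} therefore gives
\[
\per B/n!\le\exp\Big(\tfrac14(1+Cn^{-1/2})\sum_v\rho_v^2\Big).
\]
As $\theta$ is spread, $\sum_v\rho_v^2\le(n+4\sqrt n)(|a|^2+|b|^2)$. Integrating over $a,b$ gives at most $(1-\lambda_*t^2(n+C\sqrt n))^{-2}$, which is at most $n$ if $C_2$ is large.

\emph{Step 2: Gaussian disorder.} For a standard Gaussian vector $g$ and $0\le\tau\le1$, let
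\[
X_\tau(g)=\E_\theta\big[\exp(\sqrt\tau K_\theta\cdot g-\tau|K_\theta|^2/2)\,\big|\,\theta\text{ spread}\big].
\]
Normalising the integrand defines the Gibbs measure of $g$. Fix $\tau$, and let $W=X_\tau(g)^{-s}/\E X_\tau^{-s}$. Let $g'$ be a standard Gaussian vector whose coordinates have correlation $u\in[0,1]$ with those of $g$.

Write $\langle\cdot\rangle_0$ for the average over independent $\theta,\theta'$ drawn from the Gibbs measures of $g,g'$. Write $\langle\cdot\rangle_\lambda$ for this average reweighted by $e^{\lambda q}$. Define
\[
\Phi(u,\lambda)=\E\big[W\log\langle e^{\lambda q}\rangle_0\big],\qquad v(u)=\E[W\langle q\rangle_0],\qquad V=\int_0^1v(u)\,du.
\]
Gaussian integration by parts gives $\partial_u\E f=\E[\nabla_g\cdot\nabla_{g'}f]$. Hence
\begin{align*}
\partial_u\Phi&=\tau\,\E\Big[W\Big(\langle q\rangle_\lambda-\langle K_\theta\rangle_\lambda\cdot\langle K_{\theta'}\rangle_\lambda-s\langle K_\theta\rangle_0\cdot\langle K_{\theta'}\rangle_\lambda+s\langle q\rangle_0\Big)\Big]\\
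&\le\tau\,\partial_\lambda\Phi+s\,v(u),
\end{align*}
since both subtracted terms are averages of $q\ge0$.

When $u=0$, the Gibbs measure of $g'$, averaged over $g'$, is invariant under signed permutations. So Jensen's inequality and \eqref{eq:overlap} give $\Phi(0,\lambda_*)\le\log n$. Integrating along the line $\lambda=\lambda_*-\tau u$, and using Jensen's inequality again,
\[
(\lambda_*-\tau u)\,v(u)\le\Phi(u,\lambda_*-\tau u)\le\log n+sV.
\]
Since $\int_0^1(\lambda_*-u)^{-1}du\le\log n$, this gives $V\le(\log n+sV)\log n$. Thus $sV\le\log n$, and $v(1)\le2\log n/(\lambda_*-\tau)$. Another integration by parts shows that $\partial_\tau\log\E X_\tau^{-s}=\frac12s(s+1)v(1)$. Integrating over $\tau$ yields $\E X_1^{-s}\le n$. Removing the conditioning on $\theta$ costs at most a factor of $2$.

\emph{Step 3: Rademacher disorder.} We replace the Gaussian factors by those of $Y_t$, one at a time. Fix a pair $u<v$ and all other factors. They define a probability measure $\langle\cdot\rangle$ on $\theta$. With $y=2t\cos(\theta_u-\theta_v)$, we must compare $Z=\langle e^{yg-y^2/2}\rangle$ with $1+\langle y\rangle\xi$, for a Gaussian $g$ and a sign $\xi$.

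From $\E\prod_je^{y_jg-y_j^2/2}=\exp\sum_{j<k}y_jy_k$ we find
\[
\E(Z-1)=0,\qquad\E(Z-1)^2=\langle y\rangle^2+O(t^4),\qquad\E(Z-1)^3=O(t^4).
\]
The function $x^{-s}$ lies above its cubic Taylor polynomial at $1$. Hence $\E(1+\langle y\rangle\xi)^{-s}\le(1+O(t^4))\E Z^{-s}$. Each diagonal replacement costs a factor $1+O(t^2)$. Since $t^2\le1/n$, the total cost is $O(1)$.
\end{proof}

\subsection{Recovering the partition function from the permanent}

From now on, $Y_t$ refers to $M_{n_0}$. Consider graphs $H$ in $[n_0]$ with all degrees even, where a loop contributes two to the degree. Let $\eo(H)$ be the number of Eulerian orientations of the non-loop edges. Let $\ex(H)$ be $|H|$ minus the number of non-isolated vertices. Integrating out the angles gives
\[
Y_t=\sum_H\eo(H)\,t^{|H|}M_H.
\]
Set $N'=N-3L$. If $\ex(H)\le L$ then $|H|\le N'$, so we may define
\[
\overline Y=\sum_{\ex(H)\le L}\eo(H)\,\mu_{N'-|H|}(L)\,M_H.
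\]
Lemma~\ref{lem:shift} follows from the next two claims, because $L\log N=o(L^2)$.

\begin{claim}
We always have $|\overline Y|\le N^{O(L)}\|\per(M_N+LI)\|_*$.
\end{claim}

\begin{proof}
Suppose $\ex(H)\le L$. Let $U$ be the set of vertices of degree at least four, and $D$ the set of edges meeting $U$. Then $|U|\le L$, and the degrees in $U$ sum to at most $4L$. Let $P$ be a pairing of the non-loop edges at each vertex of $U$. It decomposes the non-loop edges of $H$ into some number $c(H,P)$ of closed trails. If $v\in U$ meets $2r_v$ non-loop edges, then counting compatible pairs of orientations and pairings gives
\[
\eo(H)=\sum_P2^{c(H,P)}\Big/\prod_{v\in U}r_v!.
\]

There are $N^{O(L)}$ possible triples $(U,D,P)$; fix one. In $D$, replace each $v\in U$ by distinct spare vertices, one for each pair at $v$ and one for the loop at $v$, if there is one. Then add $L$ disjoint triangles: one on each $v\in U$ and two further spare vertices, and the rest on further spare vertices only. This uses at most $5L$ spare vertices. Call the resulting edge set $\widehat D$.

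The map $H\mapsto(H\setminus D)\cup\widehat D$ is a bijection from the graphs with the given $U$ and $D$ to the cycle packings whose edges meeting spare vertices form exactly $\widehat D$. The image of $H$ has $|H|+3L$ edges and weight $2^{L+c(H,P)}$.

Now view $\per(M_N+LI)$ as a multilinear polynomial in the entries meeting spare vertices. By \eqref{eq:cycle}, the coefficient of $M_{\widehat D}$ is
\[
2^L\sum_H2^{c(H,P)}\mu_{N'-|H|}(L)\,M_{H\setminus D},
\]
summed over $H$ with the given $U$ and $D$. By orthonormality, this is at most $\|\per(M_N+LI)\|_*$ in absolute value. Multiplying by $2^{-L}M_D/\prod_vr_v!$ and summing over triples gives $\overline Y$.
\end{proof}

\begin{claim}
With probability $1-O(1/N)$, we have $\overline Y\ge N^{-O(L)}e^{L\sqrt N-L^2/4}\sqrt{N!}$.
\end{claim}

\begin{proof}
We first show that
\begin{equation}\label{eq:count}
\sum_{|H|=k,\ \ex(H)=j}\eo(H)^2\le(k+1)^3\frac{N!}{(N-k+j)!}\cdot\frac{(4k^2)^j}{j!}.
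\end{equation}
There are at most $\binom N{k-j}k^j/j!$ degree sequences. Fix one, and make $\deg(v)/2$ copies of each vertex $v$. If $H$ has $c$ nontrivial components, Euler tours encode it by a permutation of these $k$ copies with $c$ cycles. Also $\eo(H)\le2^{j+c}$, since an Eulerian orientation is determined by its restriction to the edges outside a spanning forest. Now \eqref{eq:count} follows from $\sum_{\pi\in S_k}4^{\operatorname{cyc}(\pi)}\le(k+1)^3k!$.

Let $J=[\sqrt N+L/10,\sqrt N+2L]$ and $\Lambda=\int_Jx^{N'}\Gamma_L(dx)$. Integrating over a unit interval starting at $\sqrt N+L/2$ gives
\[
\Lambda\ge N^{-O(L)}e^{L\sqrt N-L^2/4}\sqrt{N!}.
\]
We compare $\overline Y$ with $Y^*=\int_Jx^{N'}Y_{1/x}\,\Gamma_L(dx)$. For $x\in J$ we have $n_0/x^2\le1-L/(6\sqrt N)$. So Lemma~\ref{lem:XY} and convexity give $\E(Y^*/\Lambda)^{-s}\le CN$, with $s=1/(2\log n_0)$. Since $L\ge100\log^2N$, Markov's inequality shows that $Y^*\ge2e^{-L/20}\Lambda$ with probability $1-O(1/N)$.

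The difference $Y^*-\overline Y$ has two parts. The first consists of the graphs with $\ex(H)>L$ in $Y^*$. Let $t=1/x$ with $x\in J$. By \eqref{eq:count}, the graphs with $\ex(H)>L$ and $|H|\le\sqrt N$ contribute at most $N^3\sum_{j>L}4^j/j!$ to $\E Y_t^2$. By Lemma~\ref{lem:XY}, the graphs with $|H|>\sqrt N$ contribute at most
\[
(t\sqrt N)^{2\sqrt N}\,\E Y_{1/\sqrt N}^2\le N^2e^{-L/6}.
\]
So the first part has $L^2$ norm at most $2Ne^{-L/12}\Lambda$.

The second part arises because $\mu_l(L)=\int x^l\,\Gamma_L(dx)$ is an integral over the whole line. By \eqref{eq:gauss}, for $l\le N$,
\[
\int_{\mathbb R\setminus J}|x|^l\,\Gamma_L(dx)\le C\sqrt{l!}\,e^{L\sqrt N-0.4L^2}.
\]
We use this with $l=N'-k\le N-k+j$, together with \eqref{eq:count}. It shows that the second part has $L^2$ norm at most $N^{O(L)}e^{L\sqrt N-0.4L^2}\sqrt{N!}\le e^{-L}\Lambda$.

By Markov's inequality, $|Y^*-\overline Y|\le e^{-L/20}\Lambda$ with probability $1-O(1/N)$. The claim follows.
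\end{proof}

\section{Proof of Lemma~\ref{lem:approx}: removing the shift}\label{sec:approx}

We first bound the Taylor remainder of $R$ for a GOE matrix with no eigenvalue above $E\sqrt N$. We then transfer the bound to Rademacher entries.

\subsection{An exact second moment formula}

Let $M$ be an $N\times N$ GOE matrix, and set
\[
g_1=\tfrac12(M_{11}+M_{33}),\quad g_2=\tfrac12(M_{22}+M_{44}),\quad g_3=M_{12}+M_{34},\quad g_4=M_{12}-M_{34}.
\]
These are independent, with variances $1,1,2,2$. Let $\E_{j,j'}$ denote expectation under the probability measure obtained by reweighting by $g_3^{2j}g_4^{2j'}$. The normalising constant is $(2j)!(2j')!/(j!j'!)$.

\begin{lem}\label{lem:exact}
For every bounded measurable function $h$ of the spectrum of $M$,
\[
\E\big[\per(M+zI)\per(M+z'I)\,h\big]=\sum_{l+j+j'=N}\frac{N!}{l!}\,\E_{j,j'}\big[(z+g_1)^l(z'+g_2)^l\,h\big].
\]
\end{lem}

\begin{proof}
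Let $w_1,\dots,w_4$ be vectors of $N$ variables each, with Gram matrix $Q$. For any matrix $B$, the coefficient of $\prod_iw_{1i}w_{2i}$ in $\exp(w_1^TBw_2)$ is $\per B$. So the left side is the coefficient of $\prod_iw_{1i}w_{2i}w_{3i}w_{4i}$ in $e^{zQ_{12}+z'Q_{34}}\Psi(T)$, where
\[
\Psi(T)=\E[e^{\tr(TM)/2}h],\qquad T=w_1w_2^T+w_2w_1^T+w_3w_4^T+w_4w_3^T.
\]
By orthogonal invariance, each homogeneous part of $\Psi$ is a polynomial in the traces $\tr T^r$. We have $\tr T^r=\tr(\Pi Q)^r$, where $\Pi$ is the permutation matrix of $(12)(34)$.

Terms involving a diagonal entry of $Q$ do not contribute to our coefficient, so we may set these entries to zero. Write $a=Q_{12}$, $a'=Q_{34}$, $\beta^2=Q_{13}Q_{24}$ and $\gamma^2=Q_{14}Q_{23}$. A direct calculation gives
\[
\det(x-\Pi Q)=\prod_\pm\big((x-a)(x-a')-(\beta\pm\gamma)^2\big).
\]
So we may replace $T$ by the matrix
\[
\begin{pmatrix}a&\beta+\gamma\\\beta+\gamma&a'\end{pmatrix}\oplus\begin{pmatrix}a&\beta-\gamma\\\beta-\gamma&a'\end{pmatrix}\oplus0.
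\]
Our generating function becomes
\[
\E\big[\exp\big(a(z+g_1)+a'(z'+g_2)+\beta g_3+\gamma g_4\big)\,h\big].
\]
To extract the coefficient, each $i\in[N]$ must be assigned one of the three perfect matchings of $\{1,2,3,4\}$. Hence only the monomials $(aa')^l\beta^{2j}\gamma^{2j'}$ with $l+j+j'=N$ contribute, each with multiplicity $N!\,l!\,j!\,j'!$. Expanding the exponential gives the formula.
\end{proof}

\subsection{Discarding outlying eigenvalues}

Let $\mathcal A$ be the event that $E-M/\sqrt N$ is positive definite, and let $z_0=m/\sqrt N$. When $j+j'$ is large, the reweighting in Lemma~\ref{lem:exact} plants a spike in the top left corner of $M$. As in the transition of Baik, Ben Arous and P\'ech\'e~\cite{BBP05}, this forces an eigenvalue out of the bulk.

\begin{lem}\label{lem:trunc}
For a GOE matrix and $z_0\le z\le L$, we have
\[
\E[R^{(d)}(z)^2]\le N^{3d}N!\qquad\text{and}\qquad\E[R^{(d)}(z)^2\one_{\mathcal A}]\le(N+1)^2(Cd)^dN!,
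\]
where $C$ does not depend on $C_1$.
\end{lem}

\begin{proof}
Let $p_l(x)=(\partial_x-\sqrt N)^dx^l$, and note that $|p_l(x)|\le(2N)^d\max(1,|x|)^l$. Differentiating Lemma~\ref{lem:exact} shows that $\E[R^{(d)}(z)^2h]/N!$ is a sum of at most $(N+1)^2$ terms
\begin{equation}\label{eq:term}
\frac{e^{-2z\sqrt N}}{l!}\,\E_{j,j'}\big[p_l(z+g_1)p_l(z+g_2)\,h\big].
\end{equation}
Let $\nu_l=e^{-z\sqrt N}\Gamma_z/\sqrt{l!}$. For $|h|\le1$, the term \eqref{eq:term} is at most $(\int|p_l|\,d\nu_l)^2$ in absolute value.

By \eqref{eq:gauss}, the measure $\max(1,|x|)^l\nu_l(dx)$ has mass $O(e^{-m})$ on $(-\infty,1]$. On $[1,\infty)$, its density is at most
\begin{equation}\label{eq:density}
\exp\Big(-\tfrac12(x-z-\sqrt l)^2-z(\sqrt N-\sqrt l)\Big).
\end{equation}
In particular, $\int|p_l|\,d\nu_l\le C(2N)^d$, which gives the first bound. For the second, we show that \eqref{eq:term} with $h=\one_{\mathcal A}$ is at most $(Cd)^d$. Write $k=j+j'=N-l$.

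\emph{Case 1: $k>N/100$.} Here $z(\sqrt N-\sqrt l)\ge m/200$. So $\int|p_l|\,d\nu_l\le C(2N)^de^{-m/200}\le1$.

\emph{Case 2: $k\le\sqrt N$.} The range $x<\sqrt N/2$ contributes at most $1$ to $\int|p_l|\,d\nu_l$. For $x\ge\sqrt N/2$, apply Cauchy's estimate to $e^{-u\sqrt N}(x+u)^l$ on the circle $|u|=\sqrt d$. Using $\log|1+v|\le\operatorname{Re}v+|v|^2/2$, we obtain
\begin{align*}
|p_l(x)|&\le d^{d/2}x^l\exp\Big(\sqrt d\,\big|l/x-\sqrt N\big|+\frac{ld}{2x^2}\Big)\\
&\le d^{d/2}x^l\exp\big(2\sqrt d\,(1+|x-\sqrt N|)+2d\big).
\end{align*}
Since $z\le\sqrt d$ and $\sqrt N-\sqrt l\le1$, integrating against \eqref{eq:density} gives $\int|p_l|\,d\nu_l\le(Cd)^{d/2}$.

\emph{Case 3: $\sqrt N<k\le N/100$.} Consider the conditions
\[
g_1,g_2\ge\sqrt l-\frac{\sqrt k}{20},\qquad\max(|g_3|,|g_4|)\ge\sqrt k,\qquad|M_{11}-M_{33}|,\,|M_{22}-M_{44}|\le\frac{\sqrt k}{10}.
\]
Under $\E_{j,j'}$, the variables $g_3^2/4$ and $g_4^2/4$ have gamma distributions with shapes $j+\frac12$ and $j'+\frac12$, one of which exceeds $k/2$. The differences $M_{11}-M_{33}$ and $M_{22}-M_{44}$ are Gaussians independent of $g_1,\dots,g_4$. Together with \eqref{eq:density}, this shows that outcomes violating any of the conditions contribute at most $C(2N)^{2d}(e^{-ck}+e^{-m})\le1$ to \eqref{eq:term}.

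If all the conditions hold, then $M_{11},\dots,M_{44}\ge\sqrt l-\sqrt k/10\ge\sqrt N-\sqrt k/5$. Also, one of $|M_{12}|,|M_{34}|$ is at least $\sqrt k/2$. So some unit vector $v$ supported on $[4]$ has $v^TMv\ge\sqrt N+0.3N^{1/4}$.

Condition on such an outcome of $M[[4]]$; the other entries are unaffected by the reweighting. Let $M'=M[[N]\setminus[4]]$ and $G'=(E-M'/\sqrt N)^{-1}$. Let $y$ be the restriction of $Mv/\sqrt N$ to $[N]\setminus[4]$. It has independent Gaussian coordinates of variance $1/N$, and is independent of $M'$. On $\mathcal A$, taking a Schur complement gives
\[
y^TG'y<E-v^TMv/\sqrt N\le1-0.2N^{-1/4}.
\]
But Lemma~\ref{lem:rigid} and Theorem~\ref{thm:HW} give $y^TG'y=1+O(N^{-0.3})$ except with negligible probability. Since $(2N)^{2d}=\exp(O(\log^5N))$, these outcomes also contribute at most $1$.
\end{proof}

\subsection{Transfer to Rademacher entries}

We need a smooth version of $\one_{\mathcal A}$. On $\mathcal A$, let $G=(E-M/\sqrt N)^{-1}$ and
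\[
\psi=N^{-1}\tr G+N^{-4/3}\tr G^2.
\]
Off $\mathcal A$, let $\psi=\infty$. Fix a smooth nondecreasing function $\chi$ that is $0$ on $[0,1.1]$ and $1$ on $[1.2,\infty]$, and set $h=e^{-m\chi(\psi)}$. Then $e^{-m}\le h\le\one_{\mathcal A}+e^{-m}$. By Lemma~\ref{lem:rigid}, the event $h\ne1$ has negligible probability for $M_N$.

\begin{lem}\label{lem:transfer}
Let $F$ be any real linear combination of permanents of principal submatrices. Then $\E[F^2h]$ for $M_N$ is at most $C$ times its value for a GOE matrix.
\end{lem}

This is a Lindeberg replacement argument with multiplicative errors. The only properties of $F$ we use are that it has degree at most two in the entries of each row, and at most one in each diagonal entry.

\begin{proof}
Consider a \emph{hybrid} matrix, in which each entry has a prescribed type, Rademacher or GOE. For a position $e=ij$ with $i\le j$, fix the other entries. Let $\Delta_e$ be the average of $F^2h$ over a Rademacher value of $M_e$, minus its average over a GOE value. We will show that for every hybrid,
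\begin{equation}\label{eq:gronwall}
\sum_e\E\Delta_e\le C\,\E[F^2h].
\end{equation}
This suffices. Indeed, give each entry Rademacher type independently with probability $\tau$, and let $\Phi(\tau)=\E[F^2h]$. Then $\Phi'=\sum_e\E\Delta_e\le C\Phi$, so $\Phi(1)\le e^C\Phi(0)$.

\emph{Step 1: adding a row.} Define $\psi_i$, $h_i$ and $G'$ as $\psi$, $h$ and $G$, but with vertex $i$ deleted and $N$ unchanged. Interlacing gives $\psi_i\le\psi$, so $h\le h_i$. If $\psi_i\ge1.2$, then $h=h_i$ whatever row $i$ is. Let $y=(M_{ij}/\sqrt N)_{j\ne i}$. Call row $i$ \emph{tame} if either $\psi_i\ge1.2$, or
\[
y^TG'y\le1.3,\qquad\|G'y\|\le2N^{0.2},\qquad|M_{ii}|\le N^{0.01}.
\]
Suppose that row $i$ is tame and $\psi_i<1.2$, so $\|G'\|_{\rm HS}=O(N^{2/3})$. The Schur complement $s=E-M_{ii}/\sqrt N-y^TG'y$ is at least $1/2$. Thus $\mathcal A$ holds, and $G=G'+ww^T/s$ with $w=e_i+G'y$, where $G'$ is padded with zeros. It follows that
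\begin{equation}\label{eq:G}
G_{ii}\le2,\qquad(G^2)_{ii}=O(N^{0.4}),\qquad(G^3)_{ii}=O(N^{1.07}),\qquad\psi-\psi_i=O(N^{-1/4}).
\end{equation}
In particular, $h_i\le2h$ whenever row $i$ is tame.

For a position $e$ in row $i$, let $\mathcal B_{i,e}$ be the event that row $i$ fails to be tame for some value of $M_e$ in $[-N^{0.01},N^{0.01}]$. Conditional on the entries outside row and column $i$, this has probability at most $\exp(-N^c)$. To see this, set $M_e=0$ and apply Theorem~\ref{thm:HW} to obtain $y^TG'y\le1.25$ and $\|G'y\|\le N^{0.2}$. Restoring $M_e$ changes these quantities by $o(1)$ and $o(N^{0.2})$. The same probability bound holds for the event that the actual row is not tame.

Let $\mathcal B$ be any of these events, and let $f$ have degree at most two in row $i$. Theorem~\ref{thm:hyper} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:rare}
\E[f^2\one_{\mathcal B}]\le9\exp(-N^c/2)\,\E f^2.
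\end{equation}
Since $\E F^2\le e^m\E[F^2h]$, we deduce that $\E[F^2h_i]\le3\E[F^2h]$.

\emph{Step 2: replacing an entry.} Let $e=ij$, and write $x=M_e$ and $F=a_e+b_ex+c_e(x^2-1)$. We always have $\Delta_e\le a_e^2+b_e^2$, and $\E[a_e^2+b_e^2]\le\E F^2$. So by \eqref{eq:rare}, the events $\mathcal B_{i,e}\cup\mathcal B_{j,e}$ contribute $o(\E[F^2h])$ in total to \eqref{eq:gronwall}. Assume that neither event occurs.

If $\psi_i\ge1.2$ or $\psi_j\ge1.2$, then $h$ does not depend on $x$. Otherwise \eqref{eq:G} holds at both $i$ and $j$ for all $|x|\le N^{0.01}$. For $r\in\{1,2\}$ and $1\le q\le4$, the derivative $\partial_x^q\tr G^r$ is $N^{-q/2}$ times a bounded sum of products of $q$ entries of positive powers of $G$. The indices lie in $\{i,j\}$, and the exponents sum to $r+q$. Since $G$ is positive definite, \eqref{eq:G} gives $\partial_x^q\psi=O(N^{-q/2-1/4})$. In either case, for $|x|\le N^{0.01}$,
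\[
h(x)=h(0)\big(1+\eta_1x+\eta_2x^2+\eta_3x^3+O(x^4/N^2)\big),\qquad\eta_q=O(N^{-q/2}).
\]
Discarding $|x|>N^{0.01}$ from the Gaussian average can only increase $\Delta_e$. For $i\ne j$, comparing Rademacher and Gaussian moments gives
\[
\frac{\Delta_e}{h(0)}\le-2c_e^2+O\Big(\frac{a_e^2}{N^2}+\frac{|a_eb_e|}{N^{3/2}}+\frac{b_e^2+c_e^2+|a_ec_e|}N+\frac{|b_ec_e|}{\sqrt N}\Big)\le C\Big(\frac{a_e^2}{N^2}+\frac{b_e^2}N\Big).
\]
For $i=j$ we have $c_e=0$, and the Gaussian has variance two, so
\[
\frac{\Delta_e}{h(0)}\le-b_e^2+O\Big(\frac{a_e^2+b_e^2}N+\frac{|a_eb_e|}{\sqrt N}\Big)\le\frac{Ca_e^2}N.
\]

Finally, $h(0)\le h_i$, and $h_i$ does not depend on row $i$. Write $\E_i$ for the average over row $i$. As $F$ has degree at most two in that row, orthogonality gives $\E_ia_e^2\le\E_iF^2$ and $\sum_{j\ne i}\E_ib_{ij}^2\le2\E_iF^2$. The remaining contribution to \eqref{eq:gronwall} is therefore at most $CN^{-1}\sum_i\E[F^2h_i]\le3C\,\E[F^2h]$.
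\end{proof}

\subsection{The Taylor expansion}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Let $T$ be the Taylor polynomial of $R$ at $z_0$, of degree $d-1$, evaluated at $L$. Then
\[
F:=R(L)-T=\int_{z_0}^LR^{(d)}(z)\frac{(L-z)^{d-1}}{(d-1)!}\,dz.
\]
For a GOE matrix, Lemma~\ref{lem:trunc} and Minkowski's inequality give $\E F^2\le N^{3d}N!$ and
\[
\E[F^2\one_{\mathcal A}]\le(N+1)^2\Big(\frac{Ce^2L^2}d\Big)^dN!\le e^{-2d}N!,
\]
provided $C_1$ is large. Thus $\E[F^2h]\le2e^{-2d}N!$. Since $\per(M+zI)=\sum_Sz^{|S|}\per M[[N]\setminus S]$, Lemma~\ref{lem:transfer} applies to $F$. From now on we work with $M_N$, for which it gives $\E[F^2h]\le Ce^{-2d}N!$.

We have $T=\sum_Sb_S\per M_N[[N]\setminus S]$, where $b_S$ is the corresponding Taylor polynomial of $z^{|S|}e^{-z\sqrt N}$. The $j$th derivative of this function at $z_0$ is at most $z_0^{|S|}N^{3j/2}$ in absolute value. So $|b_S|\le z_0^{|S|}N^{2d}$, and in particular $\sum_{|S|\le10m}|b_S|\le N^{11m}$. By Proposition~\ref{prop:upper}, the terms with $|S|>10m$ have total $L^2$ norm at most
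\[
(N+1)N^{2d}\sum_{s>10m}z_0^s\binom Ns\sqrt{(N-s)!}\le(N+1)N^{2d}\sqrt{N!}\sum_{s>10m}\frac{m^s}{s!}\le e^{-m}\sqrt{N!}.
\]
Hence $F'=R(L)-\sum_{|S|\le10m}b_S\per M_N[[N]\setminus S]$ also satisfies $\E[F'^2h]\le Ce^{-2d}N!$.

The polynomial $F'$ has degree at most $10L$ in the entries meeting spare vertices. Applying Theorem~\ref{thm:hyper} conditionally on $M_{n_0}$,
\begin{align*}
\Pr\big(\|F'\|_*>e^{-L^2}\sqrt{N!}\big)&\le2\cdot9^{10L}\Pr\big(|F'|\ge\tfrac12e^{-L^2}\sqrt{N!}\big)\\
&\le2\cdot9^{10L}\big(\Pr(h\ne1)+Ce^{2L^2-2d}\big)=O(1/N).\qedhere
\end{align*}
\end{proof}

\section{Proof of Lemma~\ref{lem:endgame}: absorbing the last vertices}\label{sec:endgame}

Write $M=M_n$. Borrowing the terminology of \cite{TV09,KS22}, call a submatrix \emph{heavy} if its permanent exceeds $\lambda'=2^{-\log^3n}\lambda$ in absolute value. We will find a heavy submatrix within a fixed family of size $n^{o(1)}$. A union bound over that family will then finish the proof, by the following lemma.

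\begin{lem}\label{lem:persist}
Let $A\subseteq[n]$ with $n/2\le|A|\le n-3$, and let $a,b\notin A$ be distinct. Then for every $x$,
\[
\Pr\big(|\per M-x|\le\lambda'\text{ and }M[A+a,A+b]\text{ is heavy}\big)=O\Big(\frac{n-|A|+\log^Cn}{\sqrt n}\Big).
\]
\end{lem}

\begin{proof}
List $[n]\setminus(A+b)$ as $w_1=a,w_2,\dots,w_r$, and let $A_i=A\cup\{w_1,\dots,w_i\}$. Define $D_i=\per M[A_i,A_{i-1}+b]$, except that in $D_r$ we replace the entry $M_{w_rb}$ by zero. If the event in the lemma occurs, then either $|D_{i+1}|\le\lambda'<|D_i|$ for some $i<r$, or $|\per M-x|\le\lambda'<|D_r|$.

Expanding along row $w=w_{i+1}$ gives $D_{i+1}=c_0+\sum_{j\in A_i}M_{wj}c_j$. Here the coefficients are independent of $(M_{wj})_{j\in A_i}$, and $c_{w_i}=D_i$. Let $\rho$ count the $j\in A_i$ with $|c_j|>\lambda'$. By symmetry among the vertices of $A_i$ and Theorem~\ref{thm:LO},
\[
\Pr(|D_{i+1}|\le\lambda'<|D_i|)=\frac{\E[\rho\,\one(|D_{i+1}|\le\lambda')]}{|A_i|}\le\frac{\E\sqrt\rho}{|A_i|}\le\sqrt{2/n}.
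\]

For the last event, view $\per M$ as a quadratic polynomial in the off-diagonal entries of row $w_r$. Flipping $M_{w_rb}$ changes it by $\pm4D_r$. So on the last event, this flip changes $\one(|\per M-x|\le\lambda')$. By symmetry, each of the $n-1$ flips in the row is equally likely to do so. Applying Theorem~\ref{thm:kane} at both ends of the interval bounds the probability by $O(n^{-1/2}\log^Cn)$.
\end{proof}

We enlarge a heavy principal submatrix three vertices at a time.

\begin{lem}\label{lem:triangles}
Let $V,B\subseteq[n]$ be disjoint. Condition on an outcome of $M[V]$ for which $M[A]$ is heavy, where $A\subseteq V$. Suppose that $|B|\ge200(|V\setminus A|+\log n)$. Then with probability $1-O(1/n)$, there is a set $A'$ with $V\subseteq A'\subseteq V\cup B$ and $|B\setminus A'|\le10\sqrt{|B|}$ such that $M[A']$ is heavy.
\end{lem}

\begin{proof}
To \emph{test} three vertices $u,v,w\notin A$, reveal $M[A\cup\{u,v,w\}]$, and add them to $A$ if this matrix is heavy. Its permanent, as a multilinear function of the signs $M_{uv},M_{vw},M_{uw}$, has top coefficient $2\per M[A]$. So if these three entries are unrevealed, the test succeeds with conditional probability at least $1/8$. An entry between two vertices outside the current $A$ has been revealed only if both lie in $V$, or both lie in a previously tested triple.

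First, while some vertex of $V$ is outside $A$, test it with two previously unused vertices of $B$. By the Chernoff bound, this phase ends within $|B|/2$ tests with probability $1-O(1/n)$.

Second, keep testing triples in $B\setminus A$ whose three entries are unrevealed, for as long as one exists. At most $|B|/3$ tests can succeed, so with probability $1-O(1/n)$ this phase ends within $6|B|$ tests.

At the end, at most $19|B|$ pairs among the $s=|B\setminus A|$ remaining vertices have been revealed. The unrevealed pairs form a triangle-free graph. Mantel's theorem gives $\binom s2-19|B|\le s^2/4$, so $s\le10\sqrt{|B|}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:endgame}]
Partition $[n]\setminus[n_0]$ into sets $B_0,\dots,B_4$ with
\[
|B_0|=1000\lceil\log^3n\rceil,\quad|B_2|=\lceil\log^3n\rceil,\quad|B_3|=\lceil\log^{1.6}n\rceil,\quad|B_4|=2\lceil2\log n\rceil.
\]
Then $299k\le|B_1|\le300k$. Condition on an outcome of $M_{n_0}$ satisfying $\mathcal E$, and choose $A$ and $r$ accordingly.

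Go through the vertices $w\in B_0$ in turn. If $r>0$ and $Z_{r-1}(A+w)\ge Z_r(A)/2$, replace $(A,r)$ by $(A+w,r-1)$. Given the past, $Z_{r-1}(A+w)$ is an average of squares of quadratic polynomials in row $w$, and its mean is $Z_r(A)$. By Theorem~\ref{thm:hyper}, its $L^2$ norm is at most $9Z_r(A)$. So by the Paley--Zygmund inequality, each attempt succeeds with probability at least $1/324$. With probability $1-O(1/n)$ we reach $r=0$, and then $M[A]$ is heavy.

Next apply Lemma~\ref{lem:triangles} with $B_1$, $B_2$ and $B_3$ in turn. The number of omitted vertices drops from at most $1.1k$ to $O(\log^{2.5}n)$, then to $O(\log^{1.5}n)$, and then to $O(\log^{0.8}n)$. So with probability $1-O(1/n)$ we obtain a heavy $M[A]$, where $A$ consists of all of $[n]\setminus B_4$ except for $O(\log^{0.8}n)$ vertices of $B_3$.

Finally, split $B_4$ into fixed pairs $(a,b)$. Each $\per M[A+a,A+b]$ is linear in $M_{ab}$ with coefficient $\per M[A]$, and does not involve the corresponding entries of the other pairs. So with probability at least $1-2^{-2\log n}\ge1-1/n$, one of these submatrices is heavy.

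We have shown that on $\mathcal E$, outside an event of probability $O(1/n)$, some $M[A+a,A+b]$ is heavy, where $(A,a,b)$ belongs to a fixed family of size
\[
\exp(O(\log^{0.8}n\,\log\log n))=n^{o(1)}.
\]
Every member of this family has $n-|A|=O(\log n)$. Summing the bound of Lemma~\ref{lem:persist} over the family completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We expect that $\log|\per M_n|=\frac12\log n!+O(\log n)$ with probability $1-o(1)$, as for the determinant~\cite{BM19} and for permanents with independent Gaussian entries~\cite{KL26}. Theorem~\ref{thm:main} falls short of this by a power of the logarithm. We have not optimised the exponent $6$. However, Lemma~\ref{lem:XY} already loses a factor $\exp(O(\log^2n))$, and we lose a polynomial factor for each omitted vertex. Polynomial accuracy would require improving both steps.

The exponent $1/2$ in Theorem~\ref{thm:lower} comes entirely from Lemma~\ref{lem:persist}, where we use no arithmetic information about the coefficients. We do not prove the superpolynomial bound on $\Pr(\per M_n=0)$ asked for in \cite{KS22}. That question, and the symmetric analogue of the exponential bound in \cite{HKS25}, remain open as far as we know.

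\begin{thebibliography}{99}
\bibitem{ALR87} M. Aizenman, J. L. Lebowitz and D. Ruelle, \emph{Some rigorous results on the Sherrington--Kirkpatrick spin glass model}, Comm. Math. Phys. 112 (1987), 3--20.
\bibitem{BBP05} J. Baik, G. Ben Arous and S. P\'ech\'e, \emph{Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. 33 (2005), 1643--1697.
\bibitem{Bar17} A. Barvinok, \emph{Approximating permanents and hafnians}, Discrete Anal. (2017), Paper 2.
\bibitem{BM19} P. Bourgade and K. Mody, \emph{Gaussian fluctuations of the determinant of Wigner matrices}, Electron. J. Probab. 24 (2019), Paper 96.
\bibitem{CLL06} E. Carlen, E. H. Lieb and M. Loss, \emph{An inequality of Hadamard type for permanents}, Methods Appl. Anal. 13 (2006), 1--17.
\bibitem{Cha09} S. Chatterjee, \emph{Disorder chaos and multiple valleys in spin glasses}, arXiv:0907.3381.
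\bibitem{CL19} W.-K. Chen and W.-K. Lam, \emph{Order of fluctuations of the Sherrington--Kirkpatrick model at critical temperature}, J. Stat. Phys. 176 (2019), 273--278.
\bibitem{Che26} Y. Chen, \emph{An exponential lower bound for the permanent of random Bernoulli matrix}, arXiv:2608.26707.
\bibitem{EYY12} L. Erd\H os, H.-T. Yau and J. Yin, \emph{Rigidity of eigenvalues of generalized Wigner matrices}, Adv. Math. 229 (2012), 1435--1515.
\bibitem{Erd45} P. Erd\H os, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945), 898--902.
\bibitem{HKS25} Z. Hunter, M. Kwan and L. Sauermann, \emph{Exponential anticoncentration of the permanent}, arXiv:2509.22577.
\bibitem{Kan14} D. M. Kane, \emph{The correct exponent for the Gotsman--Linial conjecture}, Comput. Complexity 23 (2014), 151--175.
\bibitem{KL26} F. Koehler and P. K. Leung, \emph{Anticoncentration of the permanent in Ginibre ensembles}, arXiv:2607.20329.
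\bibitem{KS22} M. Kwan and L. Sauermann, \emph{On the permanent of a random symmetric matrix}, Selecta Math. 28 (2022), Paper 15.
\bibitem{Mas90} P. Massart, \emph{The tight constant in the Dvoretzky--Kiefer--Wolfowitz inequality}, Ann. Probab. 18 (1990), 1269--1283.
\bibitem{OD14} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.
\bibitem{Pan26} P. Pant, \emph{Anticoncentration of complex Gaussian hafnians}, arXiv:2609.35019.
\bibitem{RV13} M. Rudelson and R. Vershynin, \emph{Hanson--Wright inequality and sub-Gaussian concentration}, Electron. Commun. Probab. 18 (2013), Paper 82.
\bibitem{TV09} T. Tao and V. Vu, \emph{On the permanent of random Bernoulli matrices}, Adv. Math. 220 (2009), 657--669.
\bibitem{Zha26} H. Zhao, \emph{Shifted anticoncentration for real Gram hafnians and symmetric Gaussian hafnians}, arXiv:2609.06526.
\end{thebibliography}

\end{document}
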